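# Real rank zero does not imply $\mathcal Z$-stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simple, separable, unital, nuclear C\*-algebras of real rank zero that fail strict comparison and hence are not $\mathcal Z$-stable. One of them has perforated $K_0$. Another is stably finite without stable rank one, is a counterexample to Elliott's conjecture within real rank zero, and is a non-separative exchange ring. The key theorem is that a spectral projection can be adjoined to a subhomogeneous algebra, keeping it subhomogeneous, without destroying a mod 2 Euler class. A short independent argument gives a nontrivial W\*-bundle all of whose fibres are the hyperfinite II$_1$ factor.

## 1. Introduction

The Toms–Winter conjecture says that finite nuclear dimension, $\mathcal Z$-stability and strict comparison are equivalent for simple, separable, nuclear, non-elementary C\*-algebras. Bosa, Brown, Sato, Tikuisis, White and Winter [BBSTWW] proved that $\mathcal Z$-stability implies finite nuclear dimension when the traces form a Bauer simplex. That restriction was removed in [CETWW], and the conjecture was completed in 2026 [EHSSTW, Th, OAI].

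It has remained unknown whether these equivalent conditions are automatic for algebras of real rank zero, where the classification programme began. This is Problem XXX of [STW]. Even without nuclearity, it has been open whether every simple C\*-algebra of real rank zero has strict comparison [ABCPV, §1.3].

None of the irregular algebras of Villadsen [V1, V2], Rørdam [R1] and Toms [T1] gives an example of real rank zero. In the positive direction, real rank zero of the uniform tracial ultrapower implies uniform property $\Gamma$ [OAI]. Liu and Zhang [LZ] recently found a $\mathcal Z$-stable, stably finite algebra of real rank zero without cancellation, but such an algebra cannot be simple.

We answer both questions negatively. An *ASH algebra* is an inductive limit of a sequence of separable subhomogeneous C\*-algebras; it is separable and nuclear. An element *over* $A$ is a matrix with entries in $A$, and traces extend to matrices without normalization.

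**Theorem A.** *There is a simple unital ASH algebra $A$ of real rank zero, with a unique tracial state $\tau$, such that:*

1. *some projection $q$ over $A$ has $\tau(q)=2$ and $1_A\not\precsim q$;*
2. *$K_0(A)^+=\{0\}\cup\{g:\tau(g)>0\}$.*

**Corollary.** *For this algebra $A$:*

- *(a) $A$ fails strict comparison, is not $\mathcal Z$-stable, and has infinite nuclear dimension.*
- *(b) $A$ and $A\otimes\mathcal Z$ are non-isomorphic simple unital ASH algebras of real rank zero with the same Elliott invariant.*
- *(c) $A$ is stably finite, but has neither cancellation of projections nor stable rank one.*
- *(d) $A$ is a non-separative exchange ring. So the separativity problem of [AGOP] for exchange rings has a negative answer.*

**Theorem B.** *There is a simple unital ASH algebra of real rank zero, with a unique tracial state, whose $K_0$-group contains an element $g\not\ge0$ with $2g>0$.*

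The last section settles three further questions by an elementary use of mod 2 Euler classes.

**Theorem C.**

1. *There is a nontrivial strictly separable W\*-bundle all of whose fibres are the hyperfinite II$_1$ factor $\mathcal R$.*
2. *This bundle has a tracial state that is discontinuous for the uniform $2$-norm.*
3. *There is a separable unital continuous field of CAR algebras with no full square-zero element.*

Part 1 answers the triviality question arising from Ozawa's work [Oz], stated as Question 3.14 of [BBSTWW]. Previously, a non-locally-trivial bundle with constant fibre was known for fibres without property $\Gamma$ [Mo], and Toms [T2] had found a simple nuclear algebra without uniform property $\Gamma$. Parts 2 and 3 give negative answers to the trace problem of [CCEGSTW] and to the Global Glimm Problem (see [TV]).

We do not settle Problem XXX under the additional hypothesis of stable rank one, nor the dichotomy problem for real rank zero.

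**Method.** Following Villadsen [V2], we obstruct comparison by an Euler class and obtain simplicity from twisted point evaluations. The new difficulty is that adjoining a spectral projection cuts the spectrum apart, which kills ordinary Euler classes.

We therefore define an Euler class on the space of all states whose GNS representation has dimension at most $N$. We first adjoin a positive contraction $h$ in place of the projection, which costs nothing. We then lower the rank of $h-h^2$ one step at a time. Each step preserves the Euler class at the price of doubling $N$.

## 2. Two topological lemmas

Spaces are locally compact, Hausdorff and second countable. We write $H_c^*$ for compactly supported sheaf cohomology with coefficients in $\mathbb F_2$, and use its standard properties [Br]. Two of them recur.

- A continuous map has a Leray spectral sequence whose coefficient sheaves have stalks $H_c^*(\text{fibre})$. In particular, if every fibre has $H_c^*=0$, then so does the total space. A proper map with nonempty convex fibres induces an isomorphism on $H_c^*$.
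- If $Z_0\subset Z$ is closed, a class in $H^r(Z,Z\setminus Z_0)$ defines a *Gysin map* $H_c^i(Z_0)\to H_c^{i+r}(Z)$. It commutes with proper pullbacks and with the exact sequences of closed subsets. Our classes will be pullbacks of Thom classes.

### Euler classes when the fibre dimension varies

Let $(F_s)_{s\in S}$ be a family of finite-dimensional Hilbert spaces, regarded as real. A *presentation* of it is a real vector bundle $E\to S$ with linear surjections $E_s\to F_s$ such that the norm of the image is a continuous function on $E$. Two presentations $E,E'$ are *compatible* if the sum map makes $E\oplus E'$ a presentation.

Let $Z(E)\subset E$ be the closed set of vectors with image zero, and put
$$\mathcal H(S,E)=H_c^{\operatorname{rank}E}(Z(E)).$$
If $S$ is compact, the *Euler class* $o(S,E)\in\mathcal H(S,E)$ is the restriction of the Thom class of $E$.

For a vector bundle presented by itself, this is the top Stiefel–Whitney class. For a trivial bundle $E=S\times T$, it is the pullback of the generator $[T]\in H_c^{\dim T}(T)$ along $Z(E)\to T$. Euler classes commute with pullback along maps of compact spaces.

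**Lemma 1.** *For compatible presentations there is an isomorphism $\mathcal H(S,E)\cong\mathcal H(S,E')$. It commutes with restriction to closed subsets of $S$, and it preserves Euler classes when $S$ is compact.*

*Proof.* It suffices to compare $E$ with $E\oplus E'$. The set $Z(E)$ is the zero set of the section $(e,e')\mapsto e'$ on $Z(E\oplus E')$. This gives a Gysin map $\mathcal H(S,E)\to\mathcal H(S,E\oplus E')$, which commutes with restriction and preserves Euler classes.

The closed sets $\{s:\dim F_s\le j\}$ form a finite filtration of $S$. Over each stratum, $Z(E\oplus E')$ is a vector bundle, and the section is a bundle surjection onto $E'$ with kernel $Z(E)$. There the Gysin map is a Thom isomorphism in all degrees. The five lemma finishes the proof. ∎

### Doubling

**Lemma 2.** *Let $M$ be a connected smooth $n$-manifold without boundary, and let $f:Z\to M$ be proper and not surjective. Put $W=\{(z,z'):f(z)=f(z')\}$. Let $\iota:Z\to Z'$ and $\mu:W\to Z'$ be proper maps such that*
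$$\mu(z,z')=\mu(z',z),\qquad \mu(z,z)=\iota(z),$$
*and such that $\mu$ is properly homotopic to $\iota\circ\mathrm{pr}_1$. Then $\iota^*:H_c^n(Z')\to H_c^n(Z)$ is zero.*

*Proof.* Let $\mathbb Z/2$ act on $Z\times Z$ by the flip. Equivariant cohomology means $H_c^*$ of the Borel construction formed with a sphere of dimension greater than $2n$. Let $w$ be the degree one generator for a point.

We use Steenrod's description of the equivariant cohomology of a square [SE, Ch. VII–VIII; Ha, Ch. 8]. Every equivariant class of degree $2n$ on $Z\times Z$ has the form
$$\sum_{d\le n}w^{2n-2d}\,\mathsf P(\alpha_d)+\operatorname{tr}(\eta),\qquad \alpha_d\in H_c^d(Z).\tag{1}$$
The power $\mathsf P(\alpha_d)$ has underlying class $\alpha_d\otimes\alpha_d$, and it restricts on the diagonal to $\sum_s w^{d-s}Sq^s\alpha_d$. The transfer $\operatorname{tr}(\eta)$ has underlying class $\eta+\mathrm{flip}^*\eta$, and it restricts to zero on the diagonal. The statement for finite pointed complexes implies this one by continuity, applied to the one-point compactification of $Z$.

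Let $\beta'\in H_c^n(Z')$ and $\beta=\iota^*\beta'$. Since $\mu$ is symmetric, $\mu^*\beta'$ is an equivariant class on $W$. The equivariant Thom class of the diagonal in $M\times M$ gives a Gysin map from $W$ to $Z\times Z$. Let $\Lambda$ be the image of $\mu^*\beta'$, and write it in the form (1).

The normal bundle of the diagonal is $TM\otimes\mathrm{sign}$. So $\Lambda$ restricts on the diagonal of $Z\times Z$ to
$$\beta\,\big(w^n+f^*w_1(M)\,w^{n-1}+\dots+f^*w_n(M)\big).$$
Compare this with the restriction of (1), in order of increasing degree in $H_c^*(Z)$. We get $\alpha_d=0$ for $d<n$ and $\alpha_n=\beta$. Thus the underlying class of $\Lambda$ is $\beta\otimes\beta+\eta+\mathrm{flip}^*\eta$.

On the other hand, the underlying class of $\mu^*\beta'$ is $\mathrm{pr}_1^*\beta$. Also, $W$ is the preimage of the graph of $f$ under $1\times f:Z\times Z\to Z\times M$. By naturality of Gysin maps, the underlying class of $\Lambda$ lies in the image of $(1\times f)^*$.

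Now $f^*$ vanishes on $H_c^n(M)$, because a generator can be supported in a ball missed by $f$. Hence the Künneth component of bidegree $(n,n)$ vanishes:
$$\beta\otimes\beta=\eta_{n,n}+\mathrm{flip}^*\eta_{n,n}.$$
For any functional $\lambda:H_c^n(Z)\to\mathbb F_2$, applying $\lambda\otimes\lambda$ gives $\lambda(\beta)^2=0$. So $\beta=0$. ∎

## 3. Obstructed pairs

A *block* is a unital, finitely generated, subhomogeneous C\*-algebra. Matrix algebras over blocks and tensor products of blocks are blocks. So are full corners: if $1=\sum a_iea_i^*$, then $eBe$ is generated by the elements $ea_ie$ and $ea_i^*ba_je$, where $b$ is $1$ or a generator of $B$.

Let $B$ be any unital, finitely generated C\*-algebra. Consider pairs $(\pi,V)$, where $\pi$ is a unital representation on $H$ and $V:\mathbb C^k\to H$ satisfies $\operatorname{Tr}V^*V=1$. The pair is *minimal* if $\pi(B)V\mathbb C^k$ spans $H$. A minimal pair is determined, up to a unique unitary equivalence, by the completely positive map $\Phi(b)=V^*\pi(b)V$.

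Let $K_N(B,k)$ be the set of these maps with $\dim H\le N$, with the topology of pointwise convergence. It has three elementary properties.

- It is compact and metrizable. Indeed, it is a continuous image of the space of all pairs, minimal or not, on $\mathbb C^n$ with $n\le N$.
- A convex combination of two of its points lies in $K_{2N}(B,k)$, by taking a direct sum.
- It has finite covering dimension. In an $n$-dimensional representation, words of length at most $n^2$ in self-adjoint generators span the image of $B$. Applying this to the direct sum of two representations shows that finitely many words separate the points of $K_N(B,k)$.

Identify $V$ with the unit vector $\xi=(Ve_1,\dots,Ve_k)\in H^k$. For a projection $p\in M_k(B)$, let $S_N(B,p)\subset K_N(B,k)$ be the closed subset where $\pi(p)\xi=\xi$. We may view it as a set of states on $pM_k(B)p$.

For a *positive element* $q\in M_l(B)$, consider the family of Hilbert spaces $\pi(q)H^l$ over $S_N(B,p)$. It has *standard presentations*
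$$T\ni x\longmapsto\pi(qx)\xi,$$
where $T\subset M_{l,k}(B)$ is a sufficiently large finite-dimensional complex subspace. The bound on word length shows that such a $T$ exists. Any two standard presentations are compatible.

**Definition.** The pair $(p,q)$ is *$N$-obstructed over $B$* if this family has nonzero Euler class on $S_N(B,p)$. It is *obstructed* if this holds for some $N$.

By Lemma 1, we may compute with any compatible presentation. It suffices to find a nonzero Euler class after pulling back to some compact space. In particular, an $N$-obstructed pair is $N'$-obstructed for every $N'\ge N$.

**Lemma 3.**

- *(a) If $(p,q)$ is obstructed and $q$ is a projection, then $p\not\precsim q$.*
- *(b) If $(p,q)$ is $N$-obstructed, $p\precsim p'$, and $z$ is a matrix over $B$, then $(p',zqz^*)$ is $N$-obstructed.*
- *(c) Suppose $B$ and $B'=eM_r(B)e$ are blocks. There is a constant $c$ such that any pair over $B'$ that is $N$-obstructed over one of $B,B'$ is $cN$-obstructed over the other.*

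*Proof.* (a) Suppose $x^*x=p$ and $xx^*\le q$, and include $x$ in $T$. Then $\|\pi(qx)\xi\|=1$ everywhere. So the proper map from the zero set to $T$ misses $x$, and it pulls $[T]$ back to zero.

(b) If $u^*u=p$ and $uu^*\le p'$, then $(\pi,\xi)\mapsto(\pi,\pi(u)\xi)$ maps $S_N(B,p)$ to $S_N(B,p')$ and leaves $H$ unchanged. Next, $\pi(z)$ maps the range of $\pi(q)$ onto the range of $\pi(zqz^*)$. Composing a presentation with $\pi(z)$ enlarges its zero set, and the new Euler class restricts to the old one.

(c) The assignment $H\mapsto\pi(e)H^r$ matches the irreducible representations of $B$ not vanishing on $e$ with the irreducible representations of $B'$. It therefore matches minimal pairs for $p$. It leaves the state on the corner of $p$, and the range of $q$, unchanged. It changes dimensions by a bounded factor in both directions, since $B$ is subhomogeneous. ∎

**Example 4.** Let $q_0$ be a rank two projection over $C(S^4)$ whose class $c_2$ generates $H^4(S^4;\mathbb Z)$. Then $(1_{k+1},q_0\oplus1_k)$ is $1$-obstructed for every $k\ge0$.

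Indeed, $S_1=S^4\times\mathbb{CP}^k$, and the family is the vector bundle $(q_0\oplus1_k)\otimes\mathcal O(1)$. With $t=c_1(\mathcal O(1))$, its Euler class is $(c_2+t^2)t^k=c_2t^k$, which is nonzero mod 2.

## 4. Adjoining a spectral projection

**Theorem 5.** *Let $B$ be a block, let $a\in M_r(B)$ be self-adjoint, let $\alpha<\beta$, and let $N\ge1$. Put $c_+=(a-\beta)_+$ and $c_-=(\alpha-a)_+$. There are a unital inclusion of $B$ in a block $D$, a projection $P\in M_r(D)$ with*
$$Pc_+=c_+,\qquad Pc_-=0,$$
*and an integer $N'$, such that every pair that is $N$-obstructed over $B$ is $N'$-obstructed over $D$.*

*Proof.* An algebra containing $M_r(B)$ unitally has the form $M_r(D)$ with $B\subset D$. So by Lemma 3 we may assume $r=1$.

Let $C$ be the universal C\*-algebra generated by a unital image of $B$ and a positive contraction $h$ with $hc_+=c_+$ and $hc_-=0$. Let $\bar C$ be its quotient by the relation $h=h^2$, and let $P$ be the image of $h$.

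Fix a projection $p\in M_k(B)$ and $q\in M_l(B)_+$. Let $S_n^m\subset S_n(C,p)$ consist of the minimal pairs $(\rho,\xi)$ with $\operatorname{rank}\rho(h-h^2)\le m$. This set is closed, because rank is lower semicontinuous. Moreover
$$S_n^n=S_n(C,p),\qquad S_n^0=S_n(\bar C,p).$$

> **Claim.** Let $m,n\ge1$. If the Euler class of $q$ is nonzero on $S_n^m$, then it is nonzero on $S_{2n}^{m-1}$.

The Claim implies the theorem, as follows. Sending $h$ to a suitable continuous function of $a$ defines a retraction $C\to B$. So a pair that is $N$-obstructed over $B$ has nonzero Euler class on $S_N^N$. After $N$ applications of the Claim, it is $N'$-obstructed over $\bar C$, where $N'=2^NN$.

Enlarge $N'$ so that it bounds the dimensions of the irreducible representations of $B$. Let $D$ be the image of $\bar C$ under the product of all its representations of dimension at most $N'$. Then $D$ is a block, and $S_{N'}(D,p)=S_{N'}(\bar C,p)$. Every irreducible representation of $B$ extends to $D$, by sending $P$ to a spectral projection of $a$. Hence $B\to D$ is injective.

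It remains to prove the Claim. Below, $\nu$ denotes either $n$ or $2n$.

**Step 1: reduction to one stratum.** Put $U_\nu=S_\nu^m\setminus S_\nu^{m-1}$. Fix a standard presentation at level $2n$, and omit it from the notation. We have exact sequences
$$\mathcal H(U_\nu)\to\mathcal H(S_\nu^m)\to\mathcal H(S_\nu^{m-1}),$$
compatible with restriction from $2n$ to $n$. If the Euler class vanishes on $S_{2n}^{m-1}$, then the Euler class on $S_{2n}^m$ comes from $\mathcal H(U_{2n})$. So it suffices to prove that
$$\text{the restriction }\ \mathcal H(U_{2n})\to\mathcal H(U_n)\ \text{ is zero.}\tag{2}$$

**Step 2: a convex model for $U_\nu$.** Write the points $\Phi$ of $K_\nu(\bar C,k+m)$ as minimal pairs $(\pi,V)$ with $V=(\Xi,v)$, where $\Xi:\mathbb C^k\to H$ and $v:\mathbb C^m\to H$. Let $\xi\in H^k$ correspond to $\Xi$. Let $\Omega_\nu$ be the compact subset defined by
$$\pi(p)\xi=\xi,\qquad \pi(P)v=0,\qquad \pi(c_-)v=0.$$
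A convex combination of two points of $\Omega_n$ lies in $\Omega_{2n}$. The group $G=U(m)$ acts by $V\mapsto V(1\oplus g)^*$, and this action is affine in $\Phi$.

Call $\Phi$ *free* if there is no nonzero $y\in(M_m)_+$ such that $0\oplus y$ commutes with $\Phi(\bar C)$. It is enough to test projections $y$. The free points form an open invariant set $\Omega_\nu^f$. The group $G$ acts freely on it, since an element $g$ of the stabilizer gives the commuting element $y=(1-g)^*(1-g)$. At a free point, $\xi\neq0$ and $v$ is injective; otherwise take $y=1$ or the projection onto $\ker v$.

Whenever $\xi\ne0$ and $v$ is injective, define a representation $\rho$ of $C$ on $H$ by
$$\rho|_B=\pi|_B,\qquad \rho(h)=\pi(P)+v\big(\|\xi\|^2+v^*v\big)^{-1}v^*.\tag{3}$$
The relations of $C$ hold, and $\rho(h-h^2)$ has rank $m$. Since $H$ is finite-dimensional, $\rho(C)$ is the algebra generated by $\pi(\bar C)$ and $vv^*$.

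We show that *such a $\Phi$ is free if and only if $\rho(C)\Xi\mathbb C^k$ spans $H$.*

Suppose $y\ne0$ is a projection and $0\oplus y$ commutes with $\Phi(\bar C)$. Then the ranges of $V(0\oplus y)$ and $V(1\oplus(1-y))$ generate orthogonal $\pi$-invariant subspaces. The projection $e$ onto the first satisfies $e\Xi=0$ and $ev=vy$. So $e$ is nonzero and commutes with $vv^*$, hence with $\rho(C)$.

Conversely, let $e\neq0$ be a projection commuting with $\rho(C)$, with $e\Xi=0$. Write $v=u|v|$. Then $y=u^*eu$ is a projection commuting with $|v|$, and $eV=V(0\oplus y)$. Thus $0\oplus y$ commutes with $\Phi(\bar C)$. By minimality of $(\pi,V)$, we have $y\neq0$.

Consequently $\Phi\mapsto(\rho,\xi/\|\xi\|)$ defines a map
$$\Theta:\Omega_\nu^f/G\to U_\nu .$$
It is continuous, because (3) expresses the matrix coefficients of words in $B$ and $h$ as continuous functions of $\Phi$.

It is also bijective. Given $(\rho,\xi_0)\in U_\nu$, let $\pi(P)$ be the spectral projection of $\rho(h)$ at $1$. Choose an isomorphism $v_0$ from $\mathbb C^m$ onto the range of $\rho(h-h^2)$ such that $v_0v_0^*=\rho(h)(1-\rho(h))^{-1}$ on that range. This choice is unique up to $G$. Normalizing $(\xi_0,v_0)$ gives the unique preimage.

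Finally, $\Theta^{-1}$ is continuous. Take a convergent sequence in $U_\nu$. After passing to a subsequence, realize it on one Hilbert space with $\rho_j\to\rho$ and $\xi_j\to\xi$. The limit point is the subrepresentation of $\rho$ generated by $\xi$.

The operator $\rho(h-h^2)$ has rank at most $m$, and it already has rank $m$ on this subrepresentation. Hence the $m$ eigenvalues of $\rho_j(h)$ in $(0,1)$ stay away from $0$ and $1$. So the spectral projections at $1$ converge. Along a further subsequence, the maps $v_{0,j}$ converge to a map with range in that subrepresentation. This gives convergence of the preimages, so $\Theta$ is a homeomorphism.

**Step 3: a second presentation.** Let $\mathcal T\subset M_{l,k+m}(\bar C)$ consist of all matrices with entries in a large finite-dimensional complex subspace of $\bar C$. Put $t=\dim_{\mathbb R}\mathcal T$, and let $\zeta\in H^{k+m}$ correspond to $V$. The map
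$$\mathcal T\ni x\longmapsto\pi(qx)\zeta\in\pi(q)H^l$$
is onto. It is $G$-invariant if we let $G$ act on $\mathcal T$ by $x\mapsto x(1\oplus g)^{\mathsf T}$.

So $\Omega_\nu^f\times_G\mathcal T$ is a presentation of our family over $U_\nu$. It is compatible with the standard one, since by (3) the mixed inner products are continuous in $\Phi$. Lemma 1 gives
$$\mathcal H(U_\nu)\cong H_c^t(X_\nu^f/G),\qquad X_\nu^f=\{(\Phi,x)\in\Omega_\nu^f\times\mathcal T:\pi(qx)\zeta=0\},\tag{4}$$
compatibly with restriction from $2n$ to $n$.

**Step 4: doubling.** We attach cones along the non-free locus, in the manner of Vassiliev's conical resolutions. Let $X_\nu$ be the closed set of triples $(\Phi,x,y)\in\Omega_\nu\times\mathcal T\times(M_m)_{sa}$ such that
$$\pi(qx)\zeta=0,\qquad y\ge0,\qquad 0\oplus y\text{ commutes with }\Phi(\bar C).$$
The part of $X_\nu$ where $\Phi$ is free is the open set $X_\nu^f\times\{0\}$.

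Let $Y$ be the Stiefel manifold of orthonormal $m$-frames in $\mathbb C^L$, and put $d=\dim Y$. It is a closed, $2(L-m)$-connected manifold on which $G$ acts freely. We choose $L$ at the end. Put
$$Z_\nu=X_\nu\times_GY,\qquad Z_\nu^f=X_\nu^f\times_GY,\qquad M=\big(\mathcal T\times(M_m)_{sa}\big)\times_GY .$$

On $Z_\nu\setminus Z_\nu^f$, the fibres of the map that forgets $y$ are nonzero closed convex cones containing no line. Such a cone is homeomorphic to a closed half-space, so it has $H_c^*=0$. Hence
$$H_c^*(Z_\nu^f)\cong H_c^*(Z_\nu).\tag{5}$$

Since $\dim(M_m)_{sa}=m^2=\dim G$, the connected manifold $M$ has dimension $t+d$. The map $f:Z_n\to M$ that forgets $\Phi$ is proper. It is not surjective, because $y\geq0$.

For fixed $(x,y)$, the conditions on $\Phi$ are preserved by convex combinations, since $\|\pi(qx)\zeta\|^2$ is an affine function of $\Phi$. So taking midpoints in the variable $\Phi$ defines a proper symmetric map $\mu:Z_n\times_MZ_n\to Z_{2n}$. It is the inclusion on the diagonal, and linear interpolation is a proper homotopy from $\mu$ to the first projection. By Lemma 2 and (5),
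$$H_c^{t+d}(Z_{2n}^f)\to H_c^{t+d}(Z_n^f)\quad\text{is zero.}\tag{6}$$

The map $Z_\nu^f\to X_\nu^f/G$ is a fibre bundle with fibre $Y$. Integration along the fibre,
$$H_c^{t+d}(Z_\nu^f)\to H_c^t(X_\nu^f/G),$$
commutes with restriction from $2n$ to $n$.

It is onto when $L$ is large. Indeed, the base has finite dimension, independent of $L$. By Poincaré duality, $H^{d-j}(Y)=0$ for $0<j\le2(L-m)$. So for large $L$, every differential leaving $E^{t,d}$ in the Leray spectral sequence vanishes.

Now (6) and (4) give (2). ∎

## 5. Twisting

To obtain simplicity we will use maps $b\mapsto b\oplus(\sigma(b)\otimes\ell)$, where $\sigma$ is a finite-dimensional representation and $\ell$ is a full projection. We need two ways of choosing $\ell$. Write $\ell^{\oplus s}$ for the $s$-fold direct sum.

The first choice will make $K_0$ weakly unperforated.

**Lemma 6.** *Let $(p,q)$ be obstructed over a block $B$, and let $s\ge0$. There are a block $D$, an injective homomorphism $j:B\to D$, and a full projection $\ell$ over $D$, such that $[\ell]\ge[j(1)]$ in $K_0(D)$ and $(j(p),\,j(q)\oplus\ell^{\oplus s})$ is obstructed over $D$.*

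*Proof.* We first prove two auxiliary statements.

**(i)** *Let $f$ be a projection over $B$, and let $L$ be the tautological line bundle on $\mathbb{CP}^d$. For large $d$, the pair $(p,\,q\oplus(f\otimes L))$ is obstructed over $B\otimes C(\mathbb{CP}^d)$.*

Let $T$ and $T'$ be standard presentations for $q$ and $f$ over $S_N(B,p)$, where $q$ has Euler class $o\neq0$. Over $S_N(B,p)\times\mathbb{CP}^d$, use the presentation $T\oplus(T'\otimes L)$. Its zero set contains $Z(T)\times\mathbb{CP}^d$. On this subset, the Euler class restricts to $o\times c_1(L)^{\dim_{\mathbb C}T'}$. This is nonzero when $d\ge\dim_{\mathbb C}T'$.

**(ii)** *Let $X_1,\dots,X_c$ be a closed cover of a compact metrizable space $X$. There are a unital subhomogeneous $C(X)$-algebra $R$ and a projection $\theta\in R$, with $C(X)\cong\theta R\theta$ via $f\mapsto f\theta$, such that every class in $K^0(X)$ vanishing on each $X_i$ maps to $0$ in $K_0(R)$.*

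For $c=1$ take $R=C(X)$. For the inductive step, let $(R',\theta')$ work for $X'=X_1\cup\dots\cup X_{c-1}$. Put $F=X'\cap X_c$, let $Q$ be the restriction of $M_2(R')$ to $F$, and put $e=\theta'\oplus0$. Let $R$ be the pullback of
$$M_2(R')\longrightarrow Q\longleftarrow C(X_c)\oplus(1-e)Q(1-e),$$
where the right-hand map is $(f,y)\mapsto f|_F\,e+y$. The projection $\theta=(e,1,0)$ has corner $C(X)$.

The left-hand map is surjective. The right-hand map is onto on $K_1$, because $1-e$ is full in $Q$. By the Mayer–Vietoris sequence, $K_0(R)$ injects into the sum of the $K_0$-groups of the two outer algebras. The classes in question vanish there, which proves (ii).

Now apply (i) with $f=1_s$. Apply (ii) to a closed cover of the resulting $\mathbb{CP}^d$ that trivializes $L$. Then $[L\theta]=[\theta]$ in $K_0(R)$. Replace $R$ by a finitely generated unital subalgebra containing $\theta R\theta$ and witnesses to this equality.

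By Lemma 3(c), the pair $(p\otimes\theta,\ (q\otimes\theta)\oplus(1\otimes L\theta)^{\oplus s})$ is obstructed over $B\otimes R$. Apply (i) again, with $f=(1\otimes(1-\theta))^{\oplus s}$, to obtain a line bundle $L'$ on some $\mathbb{CP}^{d'}$. Put
$$D=B\otimes R\otimes C(\mathbb{CP}^{d'}),\qquad j(b)=b\otimes\theta\otimes1,$$
$$\ell=(1\otimes L\theta\otimes1)\oplus(1\otimes(1-\theta)\otimes L').$$
The ideal generated by $\ell$ contains $\theta$ and $1-\theta$, so $\ell$ is full. Its first summand has class $[j(1)]$. ∎

The second choice works for all pairs at once, which lets us keep an obstruction in $K_0$.

**Lemma 7.** *Let $B$ be a block, $N\ge1$ and $s\ge0$. There are a unital inclusion of $B$ in a block $D$, a full projection $\ell$ over $D$, and an integer $N'$, such that:*

- *$\tau(\ell)\ge1$ for every tracial state $\tau$ on $D$;*
- *if $(p,q)$ is $N$-obstructed over $B$, then $(p,\,q\oplus\ell^{\oplus s})$ is $N'$-obstructed over $D$.*

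*Proof.* Take $d>sN$. Let $\Delta$ be the convex set of positive matrices of trace one in $M_d$, and let $\Gamma\in C(\Delta,M_d)$ be the inclusion map. We first show that $(p,\,q\oplus\Gamma^{\oplus s})$ is $N$-obstructed over $B\otimes C(\Delta)$.

Let $T$ and $T'$ be standard presentations for $q$ and $1_{sd}$ over $S_N(B,p)$. Over a point $((\pi,\xi),\gamma)$ of $S_N(B,p)\times\Delta$, the new family is presented by
$$(x,x')\longmapsto\big(\pi(qx)\xi,\ (1\otimes\gamma)\pi(x')\xi\big),\qquad \pi(x')\xi\in H^s\otimes\mathbb C^d .$$
The second component vanishes exactly when $\gamma$ kills a certain subspace of $\mathbb C^d$ of dimension at most $sN<d$.

So forgetting $\gamma$ is a proper map from the zero set to $Z(T)\times T'$ with nonempty convex fibres. It induces an isomorphism on $H_c^*$. The new Euler class is the pullback of $o\times[T']$, where $o\ne0$ is the Euler class of $q$. Hence it is nonzero.

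Apply Theorem 5 to $\Gamma$, with $\alpha=1/(3d)$ and $\beta=2/(3d)$, and let $\ell=P$. Since $\ell c_-=0$, we have $\ell=z\Gamma z^*$ for $z=\ell(\Gamma+c_-)^{-1/2}$. Lemma 3(b) gives the second assertion.

Every $\gamma\in\Delta$ has norm at least $1/d$, so $c_+\in C(\Delta,M_d)$ has rank at least one everywhere. Since $\ell\ge c_+^{1/i}$ for all $i$, the projection $\ell$ is full and $\tau(\ell)\ge1$. ∎

## 6. Proofs of Theorems A and B

### The common construction

We build blocks $B_0=C(S^4),B_1,B_2,\dots$ with unital injective connecting maps. Step $n$ has two parts.

First, given a self-adjoint $a_n\in B_n$ and $\varepsilon_n>0$, apply Theorem 5 with $\alpha=-\varepsilon_n$ and $\beta=\varepsilon_n$. This gives an inclusion $B_n\subset B_n'$.

Second, choose a unital representation $\sigma_n:B_n'\to M_{k_n}$, with $k_n\ge n$, that preserves the norms of the elements of a given finite set $F_n$. Apply Lemma 6 or Lemma 7 to $B_n'$ to get $D_n$, $j_n$ and $\ell_n$. In the case of Lemma 7, $j_n$ is the inclusion. Let $B_{n+1}$ be the corner, in matrices over $D_n$, of the full projection $j_n(1)\oplus(1_{k_n}\otimes\ell_n)$. Define
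$$\psi_n:B_n'\to B_{n+1},\qquad \psi_n(b)=j_n(b)\oplus\big(\sigma_n(b)\otimes\ell_n\big).$$
The parameters $N$ and $s$ are specified in the two proofs below.

Fix a dense sequence in each $B_n$, and one in its self-adjoint part, as $B_n$ is constructed. Arrange that the image of each of these self-adjoint elements occurs as $a_n$ with arbitrarily small $\varepsilon_n$. Arrange also that the image of each chosen element lies in $F_n$ for all large $n$. Let $A=\varinjlim B_n$, a unital ASH algebra.

**$A$ has real rank zero.** The projection $P$ adjoined for $a_n$ commutes with $c_\pm$. The element
$$P(c_++\varepsilon_n)-(1-P)(c_-+\varepsilon_n)$$
is self-adjoint, invertible, and within $2\varepsilon_n$ of $a_n$. So the invertible self-adjoint elements are dense in $A_{sa}$.

**$A$ is simple.** Let $b\ne0$ lie in some $B_i$. For large $n$, its image $b_n\in B_n'$ satisfies $\sigma_n(b_n)\neq0$. The ideal generated by $\psi_n(b_n)$ then contains $0\oplus(1_{k_n}\otimes\ell_n)$, which is full. Every nonzero ideal of $A$ meets some $B_i$ nontrivially, so $A$ is simple.

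**$A$ has a unique tracial state.** A tracial state $\tau$ on $B_{n+1}$ extends to matrices over $D_n$, and with either lemma $\tau(\ell_n)\ge\tau(j_n(1))$. Hence
$$|\tau(\psi_n(b))-\operatorname{tr}_{k_n}\sigma_n(b)|\le\frac{2\|b\|}{k_n+1},\tag{7}$$
where $\operatorname{tr}_{k_n}$ is normalized. This gives uniqueness. Existence follows by compactness, since each $B_n$ has a tracial state.

### Proof of Theorem A

Let $q_n$ be the image over $B_n$ of the projection $q_0$ of Example 4. We keep $(1,q_n)$ obstructed.

In the first part of step $n$, take $N$ such that this pair is $N$-obstructed. In the second part, use Lemma 6 with $s=\operatorname{rank}\sigma_n(q_n)$. Then $j_n(1)\le1_{B_{n+1}}$ and $q_{n+1}\sim j_n(q_n)\oplus\ell_n^{\oplus s}$. So $(1,q_{n+1})$ is obstructed over $B_{n+1}$, by Lemma 3(b) and (c).

The image $q$ of $q_0$ over $A$ has trace $2$. If $1_A\precsim q$, then $1\precsim q_n$ for some $n$, contradicting Lemma 3(a). This proves part 1.

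Let $g\in K_0(A)$ have $\tau(g)>0$. For large $n$, it comes from compatible classes $g_n\in K_0(B_n')$, and there is a fixed integer $c\geq0$ with $g_n+c[1]\ge0$. By (7), the integers $s_n=(\sigma_n)_*g_n$ satisfy $s_n/k_n\to\tau(g)$. So eventually $s_n\ge c$. In the ordered group $K_0(B_{n+1})=K_0(D_n)$, we then have
$$(\psi_n)_*g_n=(j_n)_*g_n+s_n[\ell_n]\ \ge\ (j_n)_*\big(g_n+c[1]\big)\ \ge\ 0.$$
Thus $g\ge0$. Conversely, every nonzero projection has positive trace, because $A$ is simple. ∎

### Proof of Theorem B

Let $g_0=[q_0]-[1]$, and let $g_n$ be its image in $K_0(B_n)$. A complex bundle of rank four on $S^4$ has a trivial summand of rank two. So $2g_0$ is the class of a nonzero projection.

We maintain the following property:

> There are an integer $N$ and projections $p,q,u$ over $B_n$, with $u$ full and $g_n=[q]-[p]$, such that $(p\oplus u^{\oplus k},\,q\oplus u^{\oplus k})$ is $N$-obstructed for every $k\ge0$.

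It holds for $n=0$ by Example 4. It passes to $B_n'$ by Theorem 5, since $N'$ there does not depend on the pair.

In the second part of step $n$, use Lemma 7 with $s=(\sigma_n)_*g_n$. This integer is nonnegative because $2g_n\ge0$. Then $g_{n+1}=[q\oplus\ell_n^{\oplus s}]-[p]$, and $D_n$ is a full corner of $B_{n+1}$. So Lemma 7 and Lemma 3(c) give the property for $n+1$.

If $g_n\ge0$, then $p\oplus u^{\oplus k}\precsim q\oplus u^{\oplus k}$ for some $k$, contradicting Lemma 3(a). So the limit class $g$ is not positive. On the other hand, $2g\ge0$ and $\tau(2g)=2$. ∎

### Proof of the Corollary

(a) Part 1 of Theorem A is a failure of strict comparison. Simple, unital, exact, finite, $\mathcal Z$-stable algebras have strict comparison [R2]. Simple, separable, unital, non-elementary algebras of finite nuclear dimension are $\mathcal Z$-stable [W].

(b) By part 2 of Theorem A, $K_0(A)$ is weakly unperforated. For a simple unital algebra with this property, $A\to A\otimes\mathcal Z$ induces an isomorphism of Elliott invariants [GJS].

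Since $A$ is simple, infinite-dimensional and of real rank zero, it has nonzero projections of arbitrarily small trace. So $\tau(K_0(A))$ is dense in $\mathbb R$. A simple, unital, exact, $\mathcal Z$-stable algebra with a unique trace and this density property has real rank zero [R2, §7]. This applies to $A\otimes\mathcal Z$. By (a), $A\not\cong A\otimes\mathcal Z$.

(c) The trace is faithful, so $A$ is stably finite. By part 2 of Theorem A, $[q]-[1]=[r]$ for some projection $r$. Hence $1\oplus r\oplus1_k\sim q\oplus1_k$ for some $k$. By part 1, $1\oplus r\not\sim q$. So cancellation fails, and therefore so does stable rank one.

(d) A unital C\*-algebra of real rank zero is an exchange ring [AGOP, Theorem 7.2]. In a separative monoid, $a+c=b+c$ implies $a=b$ whenever $c\le na$ and $c\le nb$ for some $n$ [AGOP, Lemma 2.1]. Since $A$ is simple, the equation in (c) violates this. ∎

## 7. Proof of Theorem C

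This section is independent of the preceding ones. Toms [T2] used characteristic classes to force certain sections to vanish. Here an ergodic action forces every self-adjoint section to be scalar somewhere.

Let $\mathcal U=\bigotimes_{i\ge1}M_2\subset\mathcal R$ be the CAR algebra, with trace $\tau$. Let $\sigma_x^{(i)},\sigma_z^{(i)}$ be the Pauli matrices in the $i$th factor. The group $G=\prod_{j\ge1}\mathbb Z/2$ acts by
$$g_{2i-1}=\operatorname{Ad}\sigma_z^{(i)},\qquad g_{2i}=\operatorname{Ad}\sigma_x^{(i)}.$$
The finite tensor products of Pauli matrices form a self-adjoint orthonormal basis $(u_\chi)$ of $L^2(\mathcal R)$. It is indexed by the finite sets $\chi\subset\mathbb N$, with $g_ju_\chi=-u_\chi$ for $j\in\chi$ and $g_ju_\chi=u_\chi$ otherwise.

Put $d_j=j4^j$. Let $G$ act on $Y=\prod_jS^{d_j}$ by the antipodal maps, with quotient $K=\prod_j\mathbb{RP}^{d_j}$. Let $\mathcal M$ be the algebra of norm-bounded, $2$-norm continuous, equivariant maps $Y\to\mathcal R$. Let $\mathcal B\subset\mathcal M$ consist of the norm continuous maps with values in $\mathcal U$.

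With the expectation $f\mapsto\tau\circ f$, the algebra $\mathcal M$ is a W\*-bundle over $K$. It is strictly separable, since it embeds isometrically in $C(Y,L^2(\mathcal R))$ for the uniform $2$-norm. The algebra $\mathcal B$ is a separable unital continuous field over $K$.

For $y^0\in Y$, the section $y\mapsto\prod_{j\in\chi}\langle y_j,y_j^0\rangle\,u_\chi$ takes the value $u_\chi$ at $y^0$. So the fibres of $\mathcal M$ are $\mathcal R$, and those of $\mathcal B$ are $\mathcal U$.

The next lemma uses the standard proof of the Borsuk–Ulam theorem for products of spheres; compare [FH].

**Lemma 8.** *Let $J\subset\mathbb N$ be nonempty and contain every integer greater than $2\min J$. Let $f_1,\dots,f_m\in\mathcal M$ be self-adjoint, with $m\le\min J$. Prescribe the coordinates $y_j$ for $j\notin J$. Then the remaining coordinates can be chosen so that every $f_a(y)$ is fixed by $g_j$ for all $j\in J$.*

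*Proof.* We need a common zero of the real functions $\tau(f_a(y)u_\chi)$ with $\chi\cap J\neq\emptyset$. By compactness, it suffices to treat the sets $\chi\subset\{1,\dots,n\}$. Fix the coordinates beyond $n$ as well.

Each function is then a section of a real line bundle over $\prod_{j\in J,\,j\le n}\mathbb{RP}^{d_j}$. Its Stiefel–Whitney class is $\sum_{j\in\chi\cap J}x_j$, in the ring $\mathbb F_2[x_j]/(x_j^{d_j+1})$.

Order monomials lexicographically, with higher indices first. The product of these linear forms has leading monomial $\prod x_j^{e_j}$, where
$$e_j=m\cdot\#\{\chi:\max(\chi\cap J)=j\}.$$
Each such $\chi$ lies in $\{1,\dots,2j\}$, so $e_j\le j4^j=d_j$. The product is therefore nonzero, and the sections have a common zero. ∎

**Parts 1 and 3.** Taking $J=\mathbb N$ shows that every self-adjoint element of $\mathcal M$ is scalar at some point. So $\mathcal M$ has no projection of constant trace $1/2$, and it is not the trivial bundle.

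If $r\in\mathcal B$ and $r^2=0$, then $r(y)+r(y)^*$ is scalar for some $y$. Then $r(y)$ is normal and nilpotent, hence zero. So $r$ is not full. Every irreducible representation of $\mathcal B$ factors through a fibre, so $\mathcal B$ has no elementary ideal-quotients. It nevertheless fails the Global Glimm Property.

**Part 2.** Let $s$ denote the first coordinate function on a sphere, and put
$$z_n(y)=\prod_{n<i\le2n}\tfrac12\big(1+s(y_{2i})\,\sigma_z^{(i)}\big).$$
This is a positive contraction in $\mathcal M$ with constant trace $2^{-n}$.

Choose disjointly supported continuous functions $\rho_n:\mathbb{RP}^{d_1}\to[0,1]$ and points $t_n$ with $\rho_n(t_n)=1$. The elements $b_k=\sum_{n\ge k}\rho_nz_n$ lie in $\mathcal M$, and $\|b_k\|_{2,u}\le2^{-k/2}$.

Let $F\subset\mathcal M_{sa}$ have $n\geq1$ elements. Apply Lemma 8 with
$$J=\{2i-1:n<i\le2n\}\cup\{j:j>4n\},$$
prescribing $[y_1]=t_n$ and $s(y_{2i})=1$ for $n<i\le2n$. At the resulting point $y$, the element $z_n(y)$ is a projection commuting with $f(y)$ for all $f\in F$.

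The state $\tau_F(f)=2^n\tau(z_n(y)f(y))$ therefore satisfies $\tau_F(ff')=\tau_F(f'f)$ for $f,f'\in F$. It also satisfies $\tau_F(b_k)=1$ for $k\le n$. A weak\* cluster point of the net $(\tau_F)$ is a tracial state taking the value $1$ on every $b_k$. Since $\|b_k\|_{2,u}\to0$, it is discontinuous. ∎

## References

- [ABCPV] P. Ara, J. Bosa, L. Cantier, E. Pardo, E. Vilalta, *Super adaptable graphs and the realization problem*, arXiv:2609.21420.
- [AGOP] P. Ara, K. Goodearl, K. O'Meara, E. Pardo, *Separative cancellation for projective modules over exchange rings*, Israel J. Math. 105 (1998).
- [BBSTWW] J. Bosa, N. Brown, Y. Sato, A. Tikuisis, S. White, W. Winter, *Covering dimension of C\*-algebras and 2-coloured classification*, Mem. Amer. Math. Soc. 257 (2019).
- [Br] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.
- [CCEGSTW] J. Carrión, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Tracially complete C\*-algebras*, arXiv:2310.20594.
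- [CETWW] J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. 224 (2021).
- [EHSSTW] S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
- [FH] E. Fadell, S. Husseini, *An ideal-valued cohomological index theory with applications to Borsuk–Ulam and Bourgin–Yang theorems*, Ergodic Theory Dynam. Systems 8\* (1988).
- [GJS] G. Gong, X. Jiang, H. Su, *Obstructions to $\mathcal Z$-stability for unital simple C\*-algebras*, Canad. Math. Bull. 43 (2000).
- [Ha] J.-C. Hausmann, *Mod Two Homology and Cohomology*, Springer, 2014.
- [LZ] Z. Liu, T. Zhang, *Approximate subhomogeneity in extensions of C\*-algebras of real rank zero*, arXiv:2611.41783.
- [Mo] K. Mommaerts, *A non-locally trivial W\*-bundle with fixed factorial fibres*, arXiv:2606.12134.
- [OAI] OpenAI, *Cuntz comparison and Jiang–Su absorption* and *Tracial projection methods and uniform property Gamma*, preprints, github.com/openai/math, 2026.
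- [Oz] N. Ozawa, *Dixmier approximation and symmetric amenability for C\*-algebras*, J. Math. Sci. Univ. Tokyo 20 (2013).
- [R1] M. Rørdam, *A simple C\*-algebra with a finite and an infinite projection*, Acta Math. 191 (2003).
- [R2] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [SE] N. Steenrod, D. Epstein, *Cohomology Operations*, Princeton University Press, 1962.
- [STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.
- [Th] H. Thiel, *Ranks of operators and pureness of C\*-algebras*, arXiv:2610.06761.
- [TV] H. Thiel, E. Vilalta, *The Global Glimm Property*, Trans. Amer. Math. Soc. 376 (2023).
- [T1] A. Toms, *On the classification problem for nuclear C\*-algebras*, Ann. of Math. 167 (2008).
- [T2] A. Toms, *Schubert calculus and uniform property $\Gamma$*, arXiv:2606.12188.
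- [V1] J. Villadsen, *Simple C\*-algebras with perforation*, J. Funct. Anal. 154 (1998).
- [V2] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).
- [W] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
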